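\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Cohomology of non-basic moduli spaces]{On the cohomology of non-basic moduli spaces of $p$-divisible $\mathcal{O}$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\La}{\Lambda}
\newcommand{\oo}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\dual}{\mathbb D}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

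\begin{abstract}
When a Hodge-Newton filtration exists, each cohomology group of a non-basic Rapoport-Zink space is parabolically induced. When it does not, the conjecture of Harris and Viehmann describes only the alternating sum of these groups.

We give a closed formula for the individual groups, up to semisimplification. It holds for $GL_n$ over any $p$-adic field, for all Newton and Hodge polygons, and at every representation whose semisimple Langlands parameter is multiplicity free. It shows that the Harris-Viehmann formula holds in each degree exactly under the Hodge-Newton condition. We also obtain a vanishing theorem for Igusa varieties which allows monodromy at $p$.
\end{abstract}
\maketitle

\section{Introduction}
We study the $\ell$-adic cohomology of moduli spaces of $p$-divisible $\oo$-modules, and more generally of local shtukas for $GL_n$. We first set up the objects involved. Let $F$ be a finite extension of $\qq_p$ with Weil group $W$. Let $\La=\overline{\qq}_\ell$ with $\ell\neq p$, and fix $\sqrt p\in\La$.

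Let $\Bun_n$ be the stack of vector bundles of rank $n$ on the Fargues-Fontaine curve of $F$. A point $b$ of $\Bun_n$ is determined by its slopes $\lambda_1>\dots>\lambda_s$ and the ranks $n_1,\dots,n_s$ of its isoclinic parts. We draw its Newton polygon as a concave polygon, and call $b$ basic if $s=1$. The associated group is $J_b=\prod_jGL_{m_j}(D_j)$, an inner form of the Levi subgroup $\prod_j GL_{n_j}$. Let $\delta_b$ be the transfer to $J_b$ of the modulus character of the block upper triangular subgroup, and let $d_b=\sum_{i<j}n_in_j(\lambda_i-\lambda_j)$. For a smooth representation $\rho$ of $J_b$ we write $i_{b!}\rho$ for the extension by zero of $(\rho\otimes\delta_b^{1/2})[-d_b]$ from the stratum of $b$. The trivial bundle is denoted by $b=1$.

Fargues and Scholze \cite{FS} attach to each algebraic representation $V$ of $GL_n$ a Hecke operator $T_V$ with an action of $W$. The standard representation will correspond to the operator which raises the degree by one. We put
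$$H^i(b,V)[\rho]=H^i(i_1^*\,T_{V^\vee}\,i_{b!}\rho).$$
For $\rho$ irreducible this is a representation of $GL_n(F)\times W$ of finite length.

\begin{remark}\label{remRZ}
Moduli of $p$-divisible $\oo_F$-modules of signature $(f(\tau))_{\tau}$, where $\tau$ runs over the embeddings of $F$, correspond to $V=\bigotimes_\tau\bigwedge^{f(\tau)}\La^n$. Let $\mathcal M_\infty$ be the Rapoport-Zink tower and $d$ its dimension. As a representation of $GL_n(F)$, the group $H^i(b,V)[\rho]$ is the cohomology in degree $i+d+d_b$ of
$$R\Gamma_c(\mathcal M_\infty,\La)\otimes^{L}_{J_b}(\rho\otimes\delta_b^{-1/2}),$$
see \cite{FS}, IX.3 and IX.6, and \cite{HI}. If only one $f(\tau)$ is nonzero, the actions of $W$ also agree up to a Tate twist. For $F$ unramified, the polygon of $b$ and the highest weight of $V$ are, up to the order of their entries, the reduced Newton polygon $\nu'$ and the reduced $\sigma$-invariant Hodge polygon $\overline\mu'$ of \cite{MV}.
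\end{remark}

By the parameter of an irreducible representation we mean its semisimple Langlands parameter. For $\rho=\boxtimes_j\rho_j$ it is the direct sum of the parameters of the $\rho_j$.

\begin{defn}
A semisimple representation $\varphi$ of $W$ is \emph{regular} if it is multiplicity free. Its graph has the set $I$ of irreducible constituents as vertices. Its set of edges $E$ consists of the pairs $e=(\sigma,\sigma(1))$ in $I$. A \emph{string} is a set of vertices of the form $\{\sigma,\sigma(1),\dots,\sigma(k-1)\}$. An edge $e=(\sigma,\sigma(1))$ cuts its connected component into two strings $I_e^-\ni\sigma$ and $I_e^+\ni\sigma(1)$.
\end{defn}

We call $\rho$ regular if it is irreducible and its parameter is regular. This condition is open and dense in every Bernstein component. For $b$ basic it holds for all discrete series, and more generally for all elliptic representations.

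By \cite{Zel}, the irreducible representations of $GL_n(F)$ with a regular parameter $\varphi$ are indexed by the subsets $S\subseteq E$. An ordering of the cuspidal support occurs in the Jacquet module of $\pi_S$ if and only if $S$ is the set of edges $(\sigma,\sigma(1))$ for which $\sigma$ precedes $\sigma(1)$. Thus $\pi_\emptyset$ is generic, and for a string $\pi_E$ is a Speh representation.

\begin{defn}\label{deftypes}
Let $\rho=\boxtimes_j\rho_j$ be a regular representation of $J_b$ with parameter $\varphi$. Put $\lambda(\sigma)=\lambda_j$ if $\sigma$ occurs in the parameter of $\rho_j$. For $U\subseteq I$ and $a\in\zz^I$ let
$$\nu(U)=\sum_{\sigma\in U}\lambda(\sigma)\dim\sigma,\qquad a(U)=\sum_{\sigma\in U}a_\sigma,\qquad x_e(a)=a(I_e^-)-\nu(I_e^-).$$
\begin{enumerate}
\item An edge $(\sigma,\sigma(1))$ is \emph{descending}, \emph{level} or \emph{ascending} according as $\lambda(\sigma)$ is greater than, equal to or less than $\lambda(\sigma(1))$.
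\item An edge $e$ is \emph{integral} if $\nu(I_e^-)\in\zz$.
\item We call $a$ \emph{balanced} if $a(C)=\nu(C)$ for each connected component $C$.
\end{enumerate}
\end{defn}

The integral edges cut $I$ into the parameters of the members of the cuspidal support of $\rho$. In particular, edges which are not level are integral. The rule that defines $\pi_S$ attaches to $\rho$ a set $S(\rho)$ of integral level edges. It is empty if $\rho$ is a discrete series representation.

\subsection{The individual cohomology groups}
The centralizer of a regular $\varphi$ is the torus $\mathbb G_m^I$. For $a\in\zz^I$ let $V_a\subseteq V$ be the corresponding weight space. It is a representation of $W$ via $\varphi$. For instance, $V_a=\bigotimes_\sigma\bigwedge^{a_\sigma}\sigma$ if $V=\bigwedge^{a(I)}\La^n$.

To each edge $e$ we attach Laurent polynomials $P_e^\pm(x)$ in a variable $t$ by the following table. All values which are not listed are zero.
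$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
e & P_e^+(x) & P_e^-(x)\\ \hline
\text{level, not in }S(\rho) & 1\quad (x\geq0) & t^{2\lceil -x\rceil-1}\quad (x<0)\\ \hline
\text{level, in }S(\rho) & t^{-1}\quad (x>0) & t^{-2x}\quad (x\leq0)\\ \hline
\text{descending} & 1\quad (x=0) & 1\quad (x=0)\\
 & 1+t^{-1}\quad (x>0) & \\ \hline
\text{ascending} & 1\quad (x=0) & 1\quad (x=0)\\
 & & t^{-2x}(1+t^{-1})\quad (x<0)
\end{array}
$$

\begin{thm}\label{thm1}
Let $b$ and $V$ be arbitrary, and let $\rho$ be a regular representation of $J_b$. Then, with coefficients in the Grothendieck group of $GL_n(F)\times W$,
$$\sum_i\big[H^i(b,V)[\rho]\big]\,t^i=\sum_{a}\sum_{S\subseteq E}\ \prod_{e\notin S}P_e^+(x_e(a))\prod_{e\in S}P_e^-(x_e(a))\cdot[\pi_S\boxtimes V_a^\vee],$$
where $a$ runs over the balanced elements of $\zz^I$.
\end{thm}

For the standard representation $V$ and the basic $b$ of degree one, this is the description of the cohomology of the Drinfeld tower by Boyer \cite{Boy} and Dat \cite{Dat}. For trivial $\rho$ that description goes back to Schneider and Stuhler \cite{SS91}. We do not use these results. For other Hodge polygons, alternating sums are studied in \cite{Far}, \cite{Shi}, \cite{HKW} and \cite{BM}. The individual groups are known when the graph has no edges: see \cite{Han2} and \cite{ALB} for irreducible $\varphi$, and \cite{Ham} and \cite{Ngu} for generic $\varphi$. In those cases the cohomology lies in a single degree.

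Near a regular parameter the stack of Langlands parameters has one node for each edge. A product over the edges is therefore what the categorical conjecture of \cite{FS} suggests. Computations of this kind at the parameter of the trivial representation appear in Hansen's lectures \cite{Han3}. Our proof does not assume any form of that conjecture.

\subsection{The Hodge-Newton condition}
Let $(n',d')$ be a breakpoint of the Newton polygon of $b$. Write $b=b'\oplus b''$, where $b'$ has rank $n'$, degree $d'$ and the larger slopes, and write $\rho=\rho'\boxtimes\rho''$. Decompose the restriction of $V$ to $M=GL_{n'}\times GL_{n-n'}$ as $\bigoplus_k V_k'\boxtimes V_k''$. With $\times$ denoting normalized parabolic induction, put
$$H^i_M(b,V)[\rho]=\bigoplus_k\bigoplus_{i'+i''=i}H^{i'}(b',V_k')[\rho']\times H^{i''}(b'',V_k'')[\rho''].$$
In this normalization the Harris-Viehmann conjecture (\cite{Har}, \cite{RV}, \cite{HI}) says that $H^*$ and $H^*_M$ have the same alternating sum.

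\begin{cor}\label{cor1}
Let $\mu$ be a dominant weight of $V$ such that all weights of $V$ are $\preceq\mu$. Assume that the Newton polygon of $b$ is $\preceq\mu$.
\begin{enumerate}
\item For regular $\rho$, each class $[H^i(b,V)[\rho]]-[H^i_M(b,V)[\rho]]$ is effective, and the alternating sum of these classes is zero.
\item These classes vanish for all $i$ and all regular $\rho$ if and only if $(n',d')$ lies on the polygon of $\mu$. It suffices to test $\rho=\delta_b^{1/2}$.
\end{enumerate}
\end{cor}

The condition in (2) is the one under which Mantovan and Viehmann \cite{MV} construct the Hodge-Newton filtration in characteristic $p$. Its consequences for cohomology were obtained, for all $\rho$ and in increasing generality, in \cite{Man}, \cite{She}, \cite{Han1}, \cite{GI}, \cite{HI}, \cite{NZ} and \cite{Wu}. The corollary shows that the condition is also necessary, and Theorem \ref{thm1} lists the terms which appear when it fails.

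\begin{remark}
Consider $p$-divisible groups of height $5$ and dimension $2$ with slopes $1/2$ and $1/3$. Take $\rho=\delta_b^{1/2}$, so that we compute the $J_b$-homology of $R\Gamma_c(\mathcal M_\infty,\La)$. In degrees $0\leq i\leq 3$ the theorem gives the induced representations $H^i_M$. In addition $H^4$ and $H^5$ are nonzero, and each is the trivial representation of $GL_5(\qq_p)$.
\end{remark}

\subsection{Igusa varieties}
Let $\mathsf F^+$ be a totally real field with $\mathsf F^+\otimes\qq_p=F$. Let $\mathsf F$ be its compositum with an imaginary quadratic field in which $p$ splits. Let $\Sh$ be one of the compact unitary Shimura varieties of \cite{Kot} and \cite{Far}, Appendix A, attached to a division algebra of degree $n$ over $\mathsf F$ which is split above $p$. Its signature is arbitrary. Fix a prime $p'\neq p$ which splits completely in $\mathsf F$ and above which the algebra splits. A subscript $\mathrm{sc}$ denotes the part which is supercuspidal at $p'$. The Igusa variety $\Ig^b$ over the Newton stratum of $b$ has dimension $d_b$.

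\begin{thm}\label{thm2}
Let $\rho$ be a regular representation of $J_b$. If $\rho\otimes\delta_b^{1/2}$ is a subquotient of $H^i(\Ig^b,\La)_{\mathrm{sc}}$, then $i=d_b$.
\end{thm}

For generic parameters, compare \cite{CS} and \cite{Ngu}. Theorem \ref{thm2} also covers, for example, automorphic representations which are Steinberg at $p$.

Section \ref{sec2} splits the Hecke operators at a regular parameter into autoequivalences $T^a$. In Section \ref{sec3} we show, by comparing degrees of subbundles, that a suitable $T^a$ moves $i_{b!}\rho$ to an induced representation on the trivial bundle, up to a shift. This statement takes over the role of the Hodge-Newton filtration. In Section \ref{sec4} we determine the shift and prove Theorem \ref{thm2}. The last section contains the proofs of Theorem \ref{thm1} and Corollary \ref{cor1}.

\section{Hecke operators at a regular parameter}\label{sec2}

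From now on $\varphi$ is regular. For $U\subseteq I$ let $\varphi_U$ be the corresponding summand, $\dim U$ its dimension, and $U^c$ the complement of $U$. Let $\partial U$ be the set of edges joining $U$ to $U^c$. We call $S\subseteq E$ \emph{$U$-adapted} if $S\cap\partial U$ is the set of those $(\sigma,\sigma(1))\in\partial U$ with $\sigma\in U$. We identify the vertices of $\varphi$ and $\varphi^\vee$ by $\sigma\mapsto\sigma^\vee$.

\subsection{Representations}
We use the following facts from \cite{Zel}, \S2, and their versions for inner forms from \cite{DKV} and \cite{Tad}. Let $b$ be basic.

\begin{itemize}
\item[(R1)] The map $\rho\mapsto S(\rho)$ is a bijection from the irreducible representations of $J_b$ with parameter $\varphi$ to the sets of integral edges. It is compatible with contragredients. If $\partial U$ consists of integral edges, then the normalized Jacquet module of $\rho$ has a nonzero component with parameters $(\varphi_U,\varphi_{U^c})$ if and only if $S(\rho)$ is $U$-adapted.
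\item[(R2)] Let $\rho'$ and $\rho''$ be irreducible with parameters $\varphi_U$ and $\varphi_{U^c}$. Then $\rho'\times\rho''$ is multiplicity free. Its constituents correspond to the sets $S(\rho')\cup S(\rho'')\cup K$ with $K\subseteq\partial U$.
\item[(R3)] Cut a string into substrings. Let $\Pi$ be a product, in some order, of irreducible representations of split groups with these parameters. For a cut edge $e$, let $U\in\{I_e^-,I_e^+\}$ be the side whose factor adjacent to $e$ comes first. Then $\Pi\cong\Pi_U\times\Pi_{U^c}$, where $\Pi_U$ and $\Pi_{U^c}$ collect the factors on the two sides. Moreover $\Pi$ has a subrepresentation $\Pi^e$ whose constituents are exactly the $U$-adapted ones.
\end{itemize}

\subsection{The functors $T^a$}
Let $\DD(\Bun_n)$ be the category $D_{\mathrm{lis}}(\Bun_n,\La)$ of \cite{FS}. For the six operations with coefficients in $\La$ we use the $\ell$-adic realization of the formalism of \cite{Sch}. Write $\dual=R\mathcal Hom(-,\La)$. For $\rho$ of finite length put $i_{b*}\rho=\dual\, i_{b!}(\rho^\vee)$. By \cite{HI} this is the direct image of $(\rho\otimes\delta_b^{1/2})[-d_b]$.

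We call an object \emph{finite} if it is supported on finitely many strata and its stalks are bounded with cohomology of finite length. This means that it is compact and universally locally acyclic, so Hecke operators preserve finiteness (\cite{FS}, VII.7 and IX.2).

The operator $T$ attached to the standard representation is given by
$$(TA)_{\EE}=R\Gamma(\{\EE'\subset\EE\},A)[n-1](\tfrac{n-1}2),$$
where $\EE/\EE'$ has length one and is supported at a given point $\infty$. It commutes with $\dual$, compatibly with $W$. The operator $T_{\det}$ is the translation $\EE\mapsto\EE(\infty)$. We normalize class field theory so that $|\cdot|$ corresponds to $\La(1)$. Then $T(A\otimes\chi\circ\det)=TA\otimes(\chi\circ\det)\otimes\chi$, where the last factor is a character of $W$.

Let $\mathcal Z$ be the connected component of the stack of parameters which contains $\varphi$. Let $R=\oo(\mathcal Z)$, and let $\mathfrak m\subset R$ be the maximal ideal of $\varphi$. By \cite{FS}, Theorem X.1.1, perfect complexes on $\mathcal Z$ act on a direct factor of $\DD(\Bun_n)$, and the bundle attached to $V$, with its action of $W$, acts as $T_V$. Let $\DD_\varphi$ consist of the objects of this factor which are killed by a power of $\mathfrak m$. For $\rho$ irreducible, $i_{b!}\rho$ and $i_{b*}\rho$ lie in $\DD_\varphi$ if and only if $\rho$ has parameter $\varphi$ (\cite{FS}, IX.7, and \cite{HKW}, Theorem 6.6.1).

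The following use of line bundles on $\mathcal Z$ is taken from \cite{ALB} and \cite{Ngu}. The point to note is that it does not require $\varphi$ to be generic.

\begin{lemma}\label{lemT}
There are autoequivalences $T^a$ of $\DD_\varphi$, for $a\in\zz^I$, with $T^aT^{a'}\cong T^{a+a'}$. They preserve finiteness, raise the degree by $a(I)$, and have the following properties.
\begin{enumerate}
\item We have $T_V\cong\bigoplus_aT^a\otimes V_a$. For finite $A$, the class of $H^i(i_1^*T_VA)$ as a representation of $GL_n(F)\times W$ is $\sum_a[H^i(i_1^*T^aA)\boxtimes V_a]$.
\item Let $\gamma\in\La[W]$ have $n$ distinct eigenvalues on $\varphi$, and let $a$ be the basis vector of $\sigma\in I$. Then $T^aA$ is the generalized eigenspace of $\gamma$ on $TA$ for any one of its eigenvalues on $\sigma$.
\item If $A\in\DD_{\varphi^\vee}$ and $\dual A\in\DD_\varphi$, then $\dual T^aA\cong T^a\dual A$.
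\end{enumerate}
\end{lemma}
\begin{proof}
As $\varphi$ is regular, $\La[W]$ surjects onto $\prod_\sigma\mathrm{End}(\sigma)$. So elements $\gamma$ as in (2) exist. The characteristic polynomial of $\gamma$ on the universal bundle $\mathcal V$ has coefficients in $R$. Replacing $R$ by an \'etale neighbourhood of $\mathfrak m$ does not change $\DD_\varphi$. We may thus assume that $\mathcal V$ is the sum of $n$ eigenline bundles.

Two nonzero vectors of $\sigma$ can be mapped to each other by elements of $\La[W]$. Hence two eigenline bundles belonging to $\sigma$, possibly for different $\gamma$, admit maps in both directions whose composite lies in $R\setminus\mathfrak m$. After shrinking the neighbourhood they are isomorphic. We obtain $\mathcal V\cong\bigoplus_\sigma\mathcal L_\sigma\otimes\sigma$, lifting the given decomposition at $\varphi$. Let $T^a$ be the action of $\bigotimes_\sigma\mathcal L_\sigma^{a_\sigma}$. This gives (2) and the decomposition in (1). As $T^a$ is a summand of a Hecke operator of degree $a(I)$, it preserves finiteness and has that degree.

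An element $w\in W$ acts on $\bigoplus_aT^a\otimes V_a$ by a block matrix. Its diagonal blocks lie in $\mathrm{End}(V_a)\otimes R$ and are congruent to $\varphi(w)$ modulo $\mathfrak m$. Since $\mathfrak m$ acts nilpotently, the two classes in (1) have the same character.

For $a\geq0$, assertion (3) follows inductively from (2) and $\dual T\cong T\dual$. The general case follows because $T_{\det}=T^{(\dim\sigma)_\sigma}$ is invertible and commutes with $\dual$.
\end{proof}

For $A\in\DD_\varphi$ we abbreviate
$$A\langle a\rangle=i_1^*T^{-a}A.$$
If $A$ is finite, this is a bounded complex with constituents among the $\pi_S$. By (1), Theorem \ref{thm1} amounts to computing $(i_{b!}\rho)\langle a\rangle$ for all $a$.

\subsection{Products}
Let $n=n_1+n_2$. Let $\Bun_P$ be the stack of extensions $0\to\EE_1\to\EE\to\EE_2\to0$ with $\EE_j$ of rank $n_j$. It has maps $\mathfrak p$ to $\Bun_n$ and $\mathfrak q$ to $\Bun_{n_1}\times\Bun_{n_2}$. For $A_j$ on the component of degree $d_j$, the normalized Eisenstein series is
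$$A_1\times A_2=\mathfrak p_!\mathfrak q^*\big((A_1\otimes|\det|^{n_2/2})\boxtimes(A_2\otimes|\det|^{-n_1/2})\big)[n_1d_2-n_2d_1].$$
We record three consequences of the definition.
\begin{itemize}
\item[(E1)] Every bundle in the support of $A_1\times A_2$ has a subbundle of rank $n_1$ and degree $d_1$.
\item[(E2)] If $d_1/n_1=d_2/n_2$, the basic stalk of $A_1\times A_2$ is the parabolic induction of the basic stalks. Indeed, if $\EE$ is semistable, then so are $\EE_1$ and $\EE_2$.
\item[(E3)] If all slopes of $b_1$ are at least as large as all slopes of $b_2$, then the extensions split, and $i_{b_1!}\rho_1\times i_{b_2!}\rho_2\cong i_{(b_1\oplus b_2)!}\rho$. Here $\rho$ is obtained from $\rho_1\boxtimes\rho_2$ by parabolic induction in the common slope, if there is one.
\end{itemize}

The triangle in the next proof is the simplest case of the compatibility of Eisenstein series with Hecke operators; compare \cite{BG}, \cite{Ham} and \cite{HHS}.

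\begin{lemma}\label{lemprod}
Let $A_1\in\DD_{\varphi_U}$ and $A_2\in\DD_{\varphi_{U^c}}$, and assume $A_1\times A_2\in\DD_\varphi$. For $a=(a_1,a_2)\in\zz^U\times\zz^{U^c}$ we have $T^a(A_1\times A_2)\cong T^{a_1}A_1\times T^{a_2}A_2$.
\end{lemma}
\begin{proof}
We claim that there is a $W$-equivariant distinguished triangle
$$A_1\times TA_2\longrightarrow T(A_1\times A_2)\longrightarrow TA_1\times A_2.$$
The middle term is computed on the stack of modifications $\EE'\subset\EE$ together with a subbundle $\EE_1'\subset\EE'$. Let $\EE_1$ be the saturation of $\EE'_1$ in $\EE$.

On the open substack where $\EE_1'=\EE_1$, giving $\EE'$ is the same as giving a modification $\EE_2'\subset\EE_2$. The closed complement is an affine bundle of rank $n_2$ over the stack of modifications $\EE_1'\subset\EE_1$. Excision and base change yield the triangle, up to shifts and twists.

Let $c=n_1d_2-n_2d_1$. The open part carries the shift $(n-1)+c=(n_2-1)+(c+n_1)$ and the twist $\frac{n-1}2-\frac{n_1}2=\frac{n_2-1}2$. The closed part carries the shift $(n-1)+c-2n_2=(n_1-1)+(c-n_2)$ and the twist $\frac{n-1}2-n_2+\frac{n_2}2=\frac{n_1-1}2$. These are the normalizations of the outer terms, which proves the claim.

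Take $\gamma$ as in Lemma \ref{lemT}(2). It has no common eigenvalue on the two outer terms. Passing to generalized eigenspaces proves the lemma for basis vectors $a$, and then inductively for $a\geq0$. Finally, $T_{\det}^{\pm1}$ visibly commutes with $\times$.
\end{proof}

\section{Translation to the trivial bundle}\label{sec3}

The following lemma is the source of all vanishing statements in this section and in Section \ref{sec5}.

\begin{lemma}\label{lemsub}
Let $A\in\DD_\varphi$ be finite and $\emptyset\neq U\subsetneq I$. Assume that $\pi_S$ occurs in $A\langle a\rangle$ for some $U$-adapted $S$. Then
$$\RHom(A,\dual(B_1\times B_2))\neq0$$
for some finite $B_1\in\DD_{\varphi_U^\vee}$ and $B_2\in\DD_{\varphi_{U^c}^\vee}$ of degrees $a(U)$ and $a(U^c)$. In particular, some bundle in the support of $A$ has a subbundle of rank $\dim U$ and degree $a(U)$.
\end{lemma}
\begin{proof}
By (R1) the Jacquet module of $A\langle a\rangle$ has a nonzero component with parameters $(\varphi_U,\varphi_{U^c})$. Let $\tau_1\boxtimes\tau_2$ be an irreducible quotient of the top cohomology of this component. Frobenius reciprocity gives
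$$0\neq\RHom(A\langle a\rangle,\tau_1\times\tau_2)=\RHom(A,T^ai_{1*}(\tau_1\times\tau_2)).$$
By Lemmas \ref{lemT}(3) and \ref{lemprod}, the last target is $\dual(B_1\times B_2)$ with $B_j=T^{a_j}i_{1!}\tau_j^\vee$. Hence $A\otimes(B_1\times B_2)\neq0$, and we apply (E1).
\end{proof}

Let $\rho$ be a regular representation of $J_b$. There is a unique balanced $a^0$ with $0\leq x_e(a^0)<1$ for all $e$. Removing the edges which are not level cuts $I$ into strings $C_1,\dots,C_r$. We order them so that their slopes weakly decrease. By (R2) and (E3),
\begin{equation}\label{eqfactor}
i_{b!}\rho\cong i_{b_1!}\rho_{C_1}\times\dots\times i_{b_r!}\rho_{C_r},
\end{equation}
where $b_j$ is basic and $\rho_{C_j}$ is irreducible with parameter $\varphi_{C_j}$. The restriction of $a^0$ to $C_j$ is the element $a^0$ attached to $\rho_{C_j}$. Let $\pi_{C_j}$ be the representation of the split group with parameter $\varphi_{C_j}$ and set of edges $S(\rho_{C_j})$, and put
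$$\Pi(\rho)=\pi_{C_1}\times\dots\times\pi_{C_r}.$$

\begin{prop}\label{proptrans}
Let $\rho$ be a regular representation of $J_b$ with parameter $\varphi$. In (1) and (2) assume that $b$ is basic, that $I$ is a string and that $a$ is balanced, and put
$$S(\rho,a)=\{e\mid x_e(a)<0\}\cup\{e\in S(\rho)\mid x_e(a)=0\}.$$
\begin{enumerate}
\item The only possible constituent of $(i_{b!}\rho)\langle a\rangle$ is $\pi_{S(\rho,a)}$.
\item Assume $-1\leq x_e(a)<1$ for $e\notin S(\rho)$, and $0\leq x_e(a)\leq1$ for $e\in S(\rho)$. Then there is an integer $m(\rho,a)$ with
$$T^{-a}i_{b!}\rho\cong i_{1!}\pi_{S(\rho,a)}[-m(\rho,a)].$$
\item For arbitrary $b$ and $\varphi$, the object $T^{-a^0}i_{b!}\rho$ is a shift of $i_{1!}\Pi(\rho)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Suppose that $\pi_S$ occurs, and let $e\in S$. Then $S$ is $U$-adapted for $U=I_e^-$. As the bundle $b$ is semistable, Lemma \ref{lemsub} gives $x_e(a)\leq0$. Assume $x_e(a)=0$. By the same lemma and (E2), $\RHom(\rho,N_1\times N_2)\neq0$ for complexes $N_1$ and $N_2$ with parameters $\varphi_U$ and $\varphi_{U^c}$. Then $e\in S(\rho)$ by (R1).

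If $e\notin S$, we argue in the same way with $U=I_e^+$. We find that $x_e(a)\geq0$, and that $e\notin S(\rho)$ in case of equality. Thus $S=S(\rho,a)$.

By \eqref{eqfactor} and Lemma \ref{lemprod}, assertion (3) for $\rho$ follows from (2) for the $\rho_{C_j}$. We prove (2) by induction on the length of the string.

Put $A=T^{-a}i_{b!}\rho$, a finite object of degree zero. By (1), the only possible constituent of $A\langle a'\rangle$ is $\pi_S$ with $S=S(\rho,a+a')$. We have $x_e(a+a')=x_e(a)+a'(I_e^-)$, and $a'(I_e^-)$ is an integer. So the assumption on $a$ gives $a'(I_e^-)\leq0$ for $e\in S$, and $a'(I_e^-)\geq0$ for $e\notin S$. As $a'(I)=0$, we have $a'(U)=\sum_{e\in\partial U}\pm a'(I_e^-)$, with the sign $+$ exactly when the first vertex of $e$ lies in $U$. Therefore
\begin{equation}\label{eqss}
a'(U)\leq0\quad\text{whenever }A\langle a'\rangle\text{ has a $U$-adapted constituent.}
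\end{equation}

Suppose that $A$ has a nonzero stalk at a non-basic point $b'$. Then $\RHom(A,i_{b'*}\tau)\neq0$ for some irreducible $\tau$, which must have parameter $\varphi$. The strings $C_j$ of $\tau^\vee$ are shorter than $I$. By induction, (3) holds for $\tau^\vee$. Dualizing, we see that $i_{b'*}\tau$ is a shift of $T^{a'}i_{1*}(\Pi(\tau^\vee)^\vee)$, where $a'$ is the element $a^0$ attached to $\tau^\vee$. Hence
$$\RHom(A\langle a'\rangle,\Pi(\tau^\vee)^\vee)\neq0.$$
Let $U$ be the set of vertices to which $\tau$ assigns the largest slope. The factors belonging to $U$ come first in $\Pi(\tau^\vee)^\vee$. So $A\langle a'\rangle$ has a $U$-adapted constituent. But $a'(U)$ is the degree of the first Harder-Narasimhan step of $b'$, which is positive. This contradicts \eqref{eqss}.

Thus $A=i_{1!}N$, and all constituents of $N$ are isomorphic to $\pi_{S(\rho,a)}$. As $T^a$ is an equivalence, $\Ext^j(N,N)=\Ext^j(\rho,\rho)$ for all $j$. There is a nonzero map from the top cohomology of $N$ to its bottom cohomology. Since negative Ext groups vanish, $N$ lies in one degree. If its length were greater than one, it would have a nonzero endomorphism which is not invertible. As $\mathrm{End}(N)=\La$, it is irreducible.
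\end{proof}

\section{The shifts and the cohomology of Igusa varieties}\label{sec4}

We determine $m(\rho,a)$ globally, following the idea used by Hansen in \cite{Han2} for irreducible parameters.

Let $\Sh$ be as in the introduction. Let $V$ be attached to its signature as in Remark \ref{remRZ}, with highest weight $\mu$. The group at $p$ is $GL_n(F)\times\qq_p^\times$. We fix a generalized eigenspace for the second factor and drop it from the notation. We use three known results.

\begin{itemize}
\item[(G1)] For each neat level away from $p$, the direct image of $\La$ from the Igusa stack is a universally locally acyclic object $\FF$ on $\Bun_n$, with a Hecke action away from $p$. We extend it by zero outside the finite set of $b\preceq\mu$. For these $b$ we have $i_b^*\FF=R\Gamma(\Ig^b,\La)$. Moreover $i_1^*T_{V^\vee}\FF=R\Gamma(\Sh,\La)[\dim\Sh]$, with infinite level at $p$. See \cite{Zha}, \cite{DHKZ} and also \cite{CHZ}.
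\item[(G2)] For $b$ basic, $i_b^*\FF$ lies in degree zero. It is a sum of copies of the space of automorphic forms, trivial at infinity, on an inner form $\mathsf I$ of the group. This form is compact modulo its centre at infinity, is $J_b$ at $p$, and is unchanged at the other primes. This is Rapoport-Zink uniformization, see \cite{Far}.
\item[(G3)] The group $H^i(\Sh,\La)_{\mathrm{sc}}$ vanishes for $i\neq\dim\Sh$. It is a direct sum of irreducible generic representations of $GL_n(F)$. Indeed, the automorphic representations which contribute have cuspidal base change to $GL_n$. See \cite{Kot}, \cite{Clo}, \cite{HT}, VI.2, and \cite{Far}, Appendix A.
\end{itemize}

Universally locally acyclic objects decompose according to parameters (\cite{HL}, Appendix). Let $\FF_\varphi$ be the summand of $\FF_{\mathrm{sc}}$ with parameter $\varphi$. It is finite, because each $J_b$ has only finitely many irreducible representations with this parameter. By (G1), (G3) and Lemma \ref{lemT}(1),
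\begin{equation}\label{eqglobal}
\FF_\varphi\langle a\rangle\text{ is a multiple of }\pi_\emptyset\text{ in degree zero whenever }V_a\neq0.
\end{equation}

\begin{lemma}\label{lemshift}
In Proposition \ref{proptrans}(2), assume that $\rho$ is cuspidal, that $b$ has degree $d$ with $0<d<n$, and that $0\leq a_\sigma\leq\dim\sigma$ for all $\sigma$. Then $m(\rho,a)$ is the least $j$ with $\Ext^j(\pi_{S(\rho,a)},\pi_\emptyset)\neq0$.
\end{lemma}
\begin{proof}
Choose $\Sh$ of signature $(d,n-d)$ at one real place and definite at the others. Then $V=\bigwedge^d\La^n$ and $V_a\neq0$.

Fix compact open subgroups of $\mathsf I(\qq_p)$ and $\mathsf I(\qq_{p'})$ which carry a type for $\rho$ and a supercuspidal type. If the level away from $pp'$ is small, their product acts freely on the adelic quotient of $\mathsf I$. So the product of the two types occurs in the space of automorphic forms. The assertion is invariant under twisting by characters. By (G2) we may therefore assume that $i_b^*\FF_\varphi$ is a representation containing $\rho$. Now
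$$\RHom(\rho,i_b^*\FF_\varphi)=\RHom(i_{b!}\rho,\FF_\varphi)=\RHom(\pi_{S(\rho,a)},\FF_\varphi\langle a\rangle)[m(\rho,a)].$$
The lowest nonzero cohomology on the left is in degree zero. We conclude by \eqref{eqglobal}.
\end{proof}

For $e=(\sigma,\sigma(1))$ let $\alpha_e\in\zz^I$ have the entry $1$ at $\sigma$, the entry $-1$ at $\sigma(1)$, and zeros elsewhere. Adding $\alpha_e$ raises $x_e$ by one and fixes the other $x_{e'}$.

\begin{prop}\label{propexact}
\begin{enumerate}
\item For every $b$ and every regular $\rho$, we have $i_{b!}\rho\cong T^{a^0}i_{1!}\Pi(\rho)$.
\item If $I$ is a string and $e\notin S$, then $T^{\alpha_e}i_{1!}\pi_S\cong i_{1!}\pi_{S\cup\{e\}}[-1]$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By \eqref{eqfactor} it suffices to show $m(\rho,a^0)=0$ when $b$ is basic and $I$ is a string. Using $T_{\det}$ we may assume that the degree $d$ satisfies $0\leq d<n$. The case $d=0$ is trivial. If the string has length $k$, the entries of $a^0$ are $\lceil jd/k\rceil-\lceil(j-1)d/k\rceil$. They lie between $0$ and $n/k$. For cuspidal $\rho$ we have $S(\rho,a^0)=\emptyset$, so Lemma \ref{lemshift} gives $m(\rho,a^0)=0$.

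In general, let $\tau$ be the product of the members of the cuspidal support of $\rho$. By the cuspidal case and Lemma \ref{lemprod}, $(i_{b!}\tau)\langle a^0\rangle$ lies in degree zero. By Proposition \ref{proptrans}(2), the constituents of $\tau$ are sent to shifts of pairwise distinct irreducible representations. No cancellation is possible, so all the shifts vanish.

(2) First let $I=\{\sigma,\sigma(1)\}$. Let $b$ be basic of degree one, and let $\rho$ be the representation of the division algebra $J_b$ with parameter $\varphi$. For the two basis vectors $a$ we have $x_e(a)=\pm\frac12$. Also $\Hom(\pi_E,\pi_\emptyset)=0$, while $\Ext^1(\pi_E,\pi_\emptyset)\neq0$ because the induced representation of length two does not split. By Lemma \ref{lemshift}, the two objects $T^{-a}i_{b!}\rho$ are $i_{1!}\pi_\emptyset$ and $i_{1!}\pi_E[-1]$. This proves the claim for such $I$.

For a longer string, multiply this isomorphism by the cuspidal representations of the remaining vertices and apply Lemma \ref{lemprod}. We find that $T^{\alpha_e}$ sends a representation with constituents $\pi_S$, $e\notin S$, to a representation placed in degree one. By Proposition \ref{proptrans}(2) it sends each $\pi_S$ to a shift of $\pi_{S\cup\{e\}}$. Again there is no cancellation, and the claim follows.
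\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $N$ be the summand of $(i_b^*\FF_\varphi\otimes\delta_b^{-1/2})[d_b]$ with the cuspidal support of $\rho$. We have to show that $N$ lies in degree zero. Let $\tau$ run over the irreducible representations with this cuspidal support, and let $L=\prod_jGL_{n_j}(F)$.

Apply Proposition \ref{propexact}(1) to each factor of $J_b$. This attaches to $\tau$ an irreducible representation $\pi_\tau$ of $L$ with the same set of edges. Since the $T^a$ are equivalences,
$$\Ext^*_L(\pi_{\tau'},\pi_\tau)=\Ext^*_{J_b}(\tau',\tau).$$
The dual of the same proposition for $\tau^\vee$ reads $i_{b*}\tau\cong T^ai_{1*}\mathrm{Ind}(\pi_\tau)$. Here $a$ is independent of $\tau$, and $|a_\sigma-\lambda(\sigma)\dim\sigma|<1$.

We check that $V_a\neq0$. Distribute each $a_\sigma$ as evenly as possible among $\dim\sigma$ coordinates. This gives $\xi\in\zz^n$ whose entries in the $j$th block are $\lfloor\lambda_j\rfloor$ or $\lceil\lambda_j\rceil$, with sum $n_j\lambda_j$. For every integer $c$,
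$$\sum_i\max(\xi_i-c,0)=\sum_jn_j\max(\lambda_j-c,0)\leq\sum_i\max(\mu_i-c,0).$$
Hence $\xi$ is majorized by $\mu$, so it is a weight of $V$.

By \eqref{eqglobal} there is an $m\geq0$ with
$$\RHom(N,\tau)=\RHom(\FF_\varphi,i_{b*}\tau)=\RHom(\pi_\emptyset,\mathrm{Ind}(\pi_\tau))^m.$$
The relevant component of the Jacquet module of $\pi_\emptyset$ is either zero or $\pi_{\tau_0}$, where $S(\tau_0)=\emptyset$. So $\RHom(N,\tau)$ is zero or $\RHom(\tau_0,\tau)^m$.

Let $h$ be the number of members of the cuspidal support. Between representations of finite length with this support, $\Ext^j$ vanishes for $j>h$. Moreover, every irreducible $\tau'$ has $\Ext^h(\tau',\tau)\neq0$ for some $\tau$ (\cite{SS97}, III.3, and \cite{NP}). We conclude first that $\Ext^j(N,\tau)=0$ for $j\notin[0,h]$. Now assume $N\neq0$, and let $u\leq v$ be the extreme degrees of its cohomology. An irreducible quotient of $H^v(N)$ gives $\Ext^{-v}(N,\tau)\neq0$ for some $\tau$. Since $\Ext^h$ is right exact, an irreducible subrepresentation of $H^u(N)$ gives $\Ext^{h-u}(N,\tau)=\Ext^h(H^u(N),\tau)\neq0$ for some $\tau$. Thus $u=v=0$.
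\end{proof}

\section{Computation of the cohomology}\label{sec5}

\subsection{Irreducible representations on the trivial bundle}
Let $I$ be a string and $b=1$. The balanced elements are the $a=\sum_ex_e\alpha_e$ with $x\in\zz^E$, and $x_e(a)=x_e$. By Proposition \ref{proptrans}(1), the complex $(i_{1!}\pi_S)\langle a\rangle$ has only the constituent $\pi_{S(\pi_S,a)}$. Let $f_S(x)\in\zz[t^{\pm1}]$ be its graded multiplicity.

\begin{lemma}\label{lemirr}
We have
$$f_S(x)=\prod_{e\notin S,\ x_e<0}t^{-2x_e-1}\prod_{e\in S,\ x_e\leq0}t^{-2x_e}\prod_{e\in S,\ x_e>0}t^{-1}.$$
\end{lemma}

We first prove a vanishing statement for induced representations.

\begin{lemma}\label{lemgap}
Let $\Pi_1$ and $\Pi_2$ be representations of finite length of split groups, with parameters $\varphi_U$ and $\varphi_{U^c}$. If $a(U)\neq0$, then $(i_{1!}(\Pi_1\times\Pi_2))\langle a\rangle$ has no $U$-adapted constituent. Here $\varphi$ may be any regular parameter.
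\end{lemma}
\begin{proof}
Let $n_1=\dim U$ and choose $m>|a(U)|$. Define $c\in\zz^I$ by $c_\sigma=m\dim\sigma$ on $U$ and $c_\sigma=0$ on $U^c$. By Lemma \ref{lemprod} and (E3), the object $A=T^ci_{1!}(\Pi_1\times\Pi_2)$ is supported on the single bundle $\oo(m)^{n_1}\oplus\oo^{n-n_1}$. A subbundle of rank $n_1$ is either the first summand, or it meets that summand in rank less than $n_1$. In the second case its degree is at most $m(n_1-1)$. So no subbundle of rank $n_1$ has degree $mn_1+a(U)$. Now apply Lemma \ref{lemsub} to $A\langle a+c\rangle$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemirr}]
Let $e\notin S$ and $S'=S\cup\{e\}$. Let $\pi^\pm$ be the irreducible representations attached to the restrictions of $S$ to $I_e^\pm$. There are exact sequences
$$0\to\pi_{S'}\to\pi^-\times\pi^+\to\pi_S\to0,\qquad 0\to\pi_S\to\pi^+\times\pi^-\to\pi_{S'}\to0.$$
If $x_e<0$, all constituents of $(i_{1!}(\pi^-\times\pi^+))\langle a\rangle$ are $I_e^-$-adapted. So this complex vanishes by Lemma \ref{lemgap}. If $x_e>0$, the same argument applies to the second sequence and $I_e^+$. Hence
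$$f_{S'}(x)=tf_S(x)\ \text{ for }x_e<0,\qquad f_S(x)=tf_{S'}(x)\ \text{ for }x_e>0.$$
Write $1_K\in\zz^E$ for the characteristic function of $K\subseteq E$. Proposition \ref{propexact}(2) gives
\begin{equation}\label{eqshift}
f_S(x-1_e)=tf_{S'}(x)\quad\text{for all }x.
\end{equation}
Combining these relations, we get $f_\emptyset(x-1_e)=f_\emptyset(x)$ for $x_e>0$, and $f_\emptyset(x-1_e)=t^2f_\emptyset(x)$ for $x_e<0$. This reduces the computation of $f_\emptyset$ to the points $x=-1_K$. There \eqref{eqshift} gives $f_\emptyset(-1_K)=t^{|K|}f_K(0)=t^{|K|}$. The formula for $S=\emptyset$ follows. The general case follows from $f_S(x)=t^{-|S|}f_\emptyset(x-1_S)$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm1}]
Put $\Pi=\Pi(\rho)$ and $a'=a-a^0$. By Lemma \ref{lemT}(1) and Proposition \ref{propexact}(1), we have to compute $(i_{1!}\Pi)\langle a'\rangle$. We may assume $a'(I)=0$.

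Let $U\neq I$ be a connected component. Then $\Pi\cong\Pi_U\times\Pi_{U^c}$, and every $S$ is $U$-adapted. By Lemma \ref{lemgap} the complex vanishes unless $a'(U)=0$. So only balanced $a$ contribute. For these, Lemma \ref{lemprod} and (E2) show that the complex is the parabolic induction of the complexes for $\Pi_U$ and $\Pi_{U^c}$. The asserted formula is multiplicative in the same way. We may therefore assume that $I$ is a string.

Write $a'=\sum x'_e\alpha_e$. Then $x'_e=\lfloor x_e(a)\rfloor$, and this equals $x_e(a)$ if $e$ is integral. Let $L$ be the set of edges which are not level, and $D\subseteq L$ the set of descending edges. The constituents of $\Pi$ are the $\pi_{S(\rho)\cup K}$ with $K\subseteq L$. Lemma \ref{lemirr} gives the contribution of each of them. At the level edges it produces the first two rows of the table, independently of $K$. It remains to treat the edges in $L$ and to determine the cancellations.

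Suppose first that there is an edge $e\in D$ with $x'_e<0$, or an edge $e\in L\setminus D$ with $x'_e>0$. Put $U=I_e^-$ in the first case and $U=I_e^+$ in the second. Then $\Pi\cong\Pi_U\times\Pi_{U^c}$ by (R3), and $a'(U)<0$. By Proposition \ref{proptrans}(1), all constituents of $(i_{1!}\Pi)\langle a'\rangle$ are $U$-adapted. So the complex vanishes by Lemma \ref{lemgap}, in agreement with the table.

Now suppose that there is no such edge, and fix $S$. If $e\in L$ and $x'_e=0$, then a set $K$ which contributes to $\pi_S$ contains $e$ exactly when $S$ does, and the factor at $e$ is $1$. At the other edges of $L$, the sign of $x'_e$ prescribes whether $e\in S$, and $K$ is unconstrained. The factors at these edges are
$$\begin{array}{lll}
e\in D,\ x'_e>0: & t^{-1}\ \text{ if }e\in K, & 1\ \text{ if }e\notin K,\\[2pt]
e\notin D,\ x'_e<0: & t^{-2x'_e-1}\ \text{ if }e\notin K,\quad & t^{-2x'_e}\ \text{ if }e\in K.
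\end{array}$$
Summing over $K$ gives the last two rows of the table. Moreover, the contribution of $K$ to $\pi_S$ lies in degree $c+|K\triangle D|$, where $\triangle$ is the symmetric difference and $c$ does not depend on $K$.

With the notation of (R3), let $\Pi_j$ be the sum of the subrepresentations $\bigcap_{e\in L\setminus L'}\Pi^e$ over all $L'\subseteq L$ with $j$ elements. This is an increasing filtration of $\Pi$. The constituents of $\Pi_j/\Pi_{j-1}$ are those with $|K\triangle D|=j$. So $\Pi_j/\Pi_{j-1}$ contributes to $\pi_S$ only in degree $c+j$, and $\Pi_{j-1}$ only in smaller degrees. The connecting homomorphisms raise the degree. Hence no copy of $\pi_S$ is cancelled, and the formula follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $U$ be the set of vertices belonging to $\rho'$. No edge of $\partial U$ is level. Apply Theorem \ref{thm1} to $\rho'$ and $\rho''$, and use (R2). This shows that $H^*_M$ is the sum of those terms of the formula for $H^*$ in which $x_e(a)=0$ for all $e\in\partial U$. Each remaining term is divisible by $1+t^{-1}$. This proves (1).

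An edge of $\partial U$ is descending if its first vertex lies in $U$, and ascending otherwise. In a nonzero term, $x_e(a)\geq0$ on descending edges and $x_e(a)\leq0$ on ascending ones. Since $V_a\neq0$, we get
$$d'+\sum_{e\in\partial U}|x_e(a)|=a(U)\leq\mu_1+\dots+\mu_{n'}.$$
So no terms remain if $(n',d')$ lies on the polygon of $\mu$.

Conversely, assume that it does not, and take $\rho=\delta_b^{1/2}$. Its parameter is a string of $n$ characters, along which the slopes weakly increase. The set $S(\rho)$ consists of all integral level edges. Let $a$ list the entries of $\mu$ in increasing order. Then $V_a\neq0$, the element $a$ is balanced, and $x_e(a)\leq0$ for all $e$. The inequality is strict for the unique edge in $\partial U$. The term for this $a$ and $S=E$ is nonzero, and it does not belong to $H^*_M$.
\end{proof}

We close with the limits of the method. Regularity is needed already in Lemma \ref{lemT}. If $\varphi$ has a repeated constituent, its centralizer is not a torus, and $T$ no longer splits into autoequivalences. We have no formula in that case. Also, Theorem \ref{thm1} gives the composition factors in each degree, but neither the extensions between them nor the monodromy operator.

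\end{document}
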